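\documentclass[11pt, leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}

\title[The Evans--Krylov exponent]{Polynomial dependence on ellipticity in the Evans--Krylov theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that solutions of concave or convex fully nonlinear equations in $\R^n$ with ellipticity ratio $K$ are of class $C^{2,\alpha}$ for $\alpha=(2K)^{-C_0n}$, where $C_0$ is an absolute constant. The proof avoids the Krylov--Safonov theory, whose H\"older exponent can be exponentially small in $K$. For $n\ge 6$ the result is optimal up to the value of $C_0$. For Pucci's equation with any fixed ratio $K>1$, we show that the best exponent decays exponentially with the dimension.
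\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

This paper concerns the size of the exponent in the interior $C^{2,\alpha}$ estimate for
\begin{equation}\label{eq}
F(D^2u)=0\quad\text{in }B_1\subset\R^n,
\end{equation}
where $F$ is concave or convex, and uniformly elliptic with ellipticity ratio $K=\Lambda/\lambda$. We show that the best exponent $\alpha_*(n,K)$ valid for all such equations satisfies
\begin{equation}\label{twosided}
(2K)^{-C_0n}\le\alpha_*(n,K)\le C\,K^{-cn},\qquad n\ge6,\quad K\ge2,
\end{equation}
with absolute constants $C_0,C,c>0$. The lower bound is our main result, and it holds for all $n\ge2$ and $K\ge1$.

\medskip

For a general uniformly elliptic $F$, solutions need not be $C^2$ \cite{NV}. Two kinds of hypotheses restore continuity of the Hessian. The first is flatness. Following Savin \cite{S}, dos Prazeres and Teixeira \cite{PT} proved that if $F$ is $C^1$ and the data are $C^{0,\alpha}$, then small solutions are $C^{2,\alpha}$, for any $\alpha<1$. This does not cover the Bellman and Pucci operators of stochastic control. They are not differentiable, and since they are homogeneous, smallness of the solution carries no information. For them one relies on the second hypothesis, concavity, and on the theorem of Evans \cite{E} and Krylov \cite{K}. That theorem gives some exponent $\alpha(n,K)>0$, and Caffarelli's Schauder theory \cite{C} applies only below it. Finding the optimal regularity for these equations is a well-known open problem; see \cite[\S4.5]{FRRO}.

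\medskip

In the plane, explicit exponents are known even without concavity (see \cite{Go} and its references), and Caffarelli, De Silva and Savin \cite{CDS} proved $C^{2,1}$ regularity for the minimum of two linear operators. Fern\'andez-Real \cite{FR} recently showed that $C^{2,1}$ regularity fails in general, by constructing homogeneous solutions of Bellman equations whose Hessians are not Lipschitz.

For $n\ge3$, the proofs of the Evans--Krylov theorem that we know \cite{E,K,CC,CS} obtain their oscillation decay from the weak Harnack inequality of Krylov and Safonov \cite{KS}, and they yield an exponent which is at best exponentially small in $K$. The loss is intrinsic to that tool: for linear equations the H\"older exponent can be as small as $e^{-cK}$ (Remark \ref{rem KS}). Guerra \cite{Gu} has established the same behavior in the De Giorgi--Nash--Moser theory. Mooney \cite{M} proved a polynomial bound for the exponent in the $W^{2,\eps}$ estimate, but to our knowledge no such bound for $\alpha_*$ was known in any dimension $n\ge3$. By \eqref{twosided}, the Hessian of a solution of a concave equation is far more regular than a general solution of a linear equation with the same ellipticity.

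\medskip

Here is the idea of the proof. Suppose $|D^2u|\le1$. As in Evans' argument, we follow the supremum of a monotone convex function of the Hessian, namely $\Theta=|D^2u+I|^2$, over shrinking balls. If it drops by a definite amount, we have made progress. Otherwise $\Theta$ is almost maximal at some point $X_0$ very close to the center. The classical proof spreads this information to a large set by the weak Harnack inequality, and the exponential loss occurs there.

We use instead that all the Taylor remainders
$$
R_h(X)=u(X+h)-u(X)-\nabla u(X)\cdot h
$$
are subsolutions of the linearized equation. By $L^2$ orthogonality there is a scale $r$, not too small, at which $u$ is flat around most points. At those points $R_h$ is determined by the Hessian for $|h|\le r$. A local maximum principle, whose constant is polynomial in $K$, carries this back to $X_0$. It shows that at scale $r$ the function $u$ lies essentially below its second order Taylor polynomial $P$ at $X_0$. But $u-P$ vanishes at $X_0$ and is a subsolution of an equation with \emph{constant} coefficients. The mean value inequality then forces $u$ to be flat around $X_0$, and the oscillation of the Hessian drops.

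\medskip

Section \ref{sec main} contains the hypotheses and the statements. Section \ref{sec flat} produces the scale of flatness, and Section \ref{sec proof} proves the $C^{2,\alpha}$ estimate. Two consequences are drawn in Section \ref{sec appl}. The examples behind the upper bounds are constructed in Section \ref{sec opt}.

\section{Hypotheses and main results}\label{sec main}

Throughout, $n\ge2$ and $K\ge1$. For $A,M\in\Sym(n)$ we write $A:M=\tr(AM)$ and $|M|^2=M:M$, and we set
$$
\cA_K=\{A\in\Sym(n):\ I\le A\le KI\}.
$$
After division by $\lambda$, our hypotheses on $F\colon\Sym(n)\to\R$ read as follows.
\begin{enumerate}
\item[(H1)] $\tr N\le F(M+N)-F(M)\le K\tr N$ for all $M,N\in\Sym(n)$ with $N\ge0$.
\item[(H2)] $F$ is concave.
\item[(H3)] $F(0)=0$.
\end{enumerate}
Convex operators are covered by passing to $-u$ and $-F(-M)$. Condition (H3) is a normalization, achieved by subtracting a multiple of $|X|^2$ from $u$. Solutions are understood in the viscosity sense \cite{CC}.

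\begin{theorem}[Polynomial exponent]\label{thm main}
There are absolute constants $C_0$ and $C$ with the following property. Let $F$ satisfy (H1)--(H3), and let $u$ be a bounded solution of \eqref{eq}. Then, with $\alpha=(2K)^{-C_0n}$,
$$
\|u\|_{C^{2,\alpha}(B_{1/2})}\le C\,n^2K^2\,\|u\|_{L^\infty(B_1)}.
$$
\end{theorem}

Upper bounds for the exponent come from homogeneous solutions. A nonzero function which is homogeneous of degree $2+\gamma\in(2,3)$ is not $C^{2,\alpha}$ near the origin for any $\alpha>\gamma$. Let $\cM(M)=\inf_{A\in\cA_K}A:M$ denote Pucci's minimal operator.

\begin{theorem}[Optimality]\label{thm opt}
Let $K>1$.
\begin{enumerate}
\item[(a)] For $n\ge4$ put
$$
p=\lfloor n/2\rfloor,\qquad \kappa=\frac{2\sqrt K}{1+K},\qquad \bar\gamma=4\Big(\int_\kappa^1s^{1-p}\,ds\Big)^{-1}.
$$
If $\bar\gamma<1$, there are $A_1,A_2\in\cA_K$ such that $\min\{A_1:D^2u,\,A_2:D^2u\}=0$ has a nonzero solution in $\R^n$, homogeneous of degree $2+\gamma$ with $0<\gamma\le\bar\gamma$.
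\item[(b)] There are $c(K)>0$ and $n_0(K)$ such that, for $n\ge n_0(K)$, Pucci's equation $\cM(D^2u)=0$ has a nonzero solution in $\R^n$, homogeneous of degree $2+\gamma$ with $0<\gamma\le e^{-c(K)n}$.
\end{enumerate}
\end{theorem}

The existence of homogeneous solutions with non-Lipschitz Hessian for finite Bellman equations is due to Fern\'andez-Real \cite{FR}. In part (a) we claim no priority for that phenomenon; what we need is the rate in $n$ and $K$.

Define $\alpha_*(n,K)$ as the supremum of the $\alpha\in(0,1)$ such that all solutions of all equations satisfying (H1)--(H3) are locally $C^{2,\alpha}$.

\begin{corollary}\label{cor two}
The bounds \eqref{twosided} hold. For each fixed $K>1$ and all large $n$, the best exponent for Pucci's equation lies between $(2K)^{-C_0n}$ and $e^{-c(K)n}$.
\end{corollary}

\begin{proof}
Only the upper bound in \eqref{twosided} needs a comment. For $n\ge6$ we have $m:=p-2\ge n/7$. For $K\ge2$ we have $\kappa^{-1}=\cosh(\frac12\log K)\ge K^{1/12}$. Hence
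$$
\alpha_*\le\bar\gamma=\frac{4m}{\kappa^{-m}-1}\le\frac{4m}{K^{m/24}(K^{m/24}-1)}\le 140\,K^{-m/24}.\qedhere
$$
\end{proof}

We do not determine the exact power of $K$. In low dimensions a larger gap remains. For $n=4,5$ our upper bound is of order $1/\log K$, and for $n=3$ we do not know whether $\alpha_*$ tends to zero as $K\to\infty$.

\section{Flatness at a good scale}\label{sec flat}

In this section and the next, $C$ denotes an absolute constant. We keep track of the other constants through the following notion.

\begin{definition}
A positive number depending only on $n$ and $K$ is \emph{tame} if it is at most $(2K)^{Cn}$ for some absolute constant $C$.
\end{definition}

The numbers $n$, $K^n$ and $C^n$ are tame. So are sums, products and fixed positive powers of tame numbers.

By a \emph{smooth solution} in a ball we mean a function $u$, smooth on the closed ball, which solves $F(D^2u)=0$ for some $F\in C^\infty$ satisfying (H1)--(H3). If $P$ is a quadratic polynomial with $F(D^2P)=0$, and $d,r>0$, then $(u-P)(X_0+rX)/(dr^2)$ is again a smooth solution, for the operator $F(d\,\cdot+D^2P)/d$.

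Given a smooth solution, set
$$
A(X)=DF(D^2u(X))\in\cA_K,\qquad \cL v=A(X):D^2v.
$$
Concavity gives
\begin{equation}\label{conc}
A(X):\big(N-D^2u(X)\big)\ge0\qquad\text{whenever }F(N)=0.
\end{equation}
Differentiating the equation, and using \eqref{conc} with $N=0$ and with $N=D^2u(X+h)$, we get
\begin{equation}\label{subs}
\cL u\le0,\qquad \cL u_e=0,\qquad \cL u_{ee}\ge0,\qquad \cL R_h\ge0
\end{equation}
for all vectors $e$ and $h$. In particular $\cL(B:D^2u)\ge0$ for each constant matrix $B\ge0$.

We begin with Trudinger's local maximum principle \cite{T}. We include a proof because the size of the constant matters.

\begin{lemma}\label{lmp}
Let $v\in C^2(\overline{B_r(X_0)})$. Suppose that at each point there is a matrix $A\in\cA_K$ with $A:D^2v\ge0$. Then
$$
v(X_0)\le(90K)^n\fint_{B_r(X_0)}v^+.
$$
\end{lemma}

\begin{proof}
We may assume that the ball is $B_1$ and that $v(0)=1$. On $\Omega=B_1\cap\{v>0\}$ put
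$$
\phi=\log v+2n\log\eta,\qquad \eta=1-|X|^2.
$$
Then $\phi(0)=0$ and $\phi\to-\infty$ at $\partial\Omega$. For $|\xi|<n$, the function $\phi-\xi\cdot X$ has a nonnegative interior maximum. Therefore $\nabla\phi(\Gamma)\supset B_n$, where
$$
\Gamma=\{X\in\Omega:\ \phi\ge-n,\ |\nabla\phi|\le n,\ D^2\phi\le0\}.
$$
On $\Gamma$ we have $|\nabla\log v|\le5n/\eta$, so that $A:D^2\log v\ge-25Kn^2\eta^{-2}$. Moreover,
$$
A:D^2(2n\log\eta)\ge-K(4n^2+8n)\eta^{-2}\ge-8Kn^2\eta^{-2}.
$$
Hence $\tr(-D^2\phi)\le-A:D^2\phi\le33Kn^2\eta^{-2}$ on $\Gamma$. The inequality $\phi\ge-n$ means $\eta^{-2n}\le e^nv$. By the arithmetic--geometric mean inequality and the area formula,
$$
n^n|B_1|\le\int_\Gamma\det(-D^2\phi)\le(33eKn)^n\int_{B_1}v^+.
$$
It remains to note that $33e<90$.
\end{proof}

The next lemma is the classical Bernstein estimate, cf.\ \cite[Chapter 9]{CC}.

\begin{lemma}\label{bern}
If $u$ is a smooth solution in $B_1$, then
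$$
\sup_{B_{1/2}}\big(|\nabla u|+|D^2u|\big)\le Cn^2K^2\sup_{B_1}|u|.
$$
\end{lemma}

\begin{proof}
Suppose that $g$ and $\Phi\ge0$ are smooth and satisfy $\cL g\ge0$ and $\cL\Phi\ge2g^2$ in $B_r(X_0)$. We claim that
\begin{equation}\label{step}
g^+(X_0)^2\le8nKr^{-2}\sup_{B_r(X_0)}\Phi.
\end{equation}
Scale to $B_1$ and let $\eta=1-|X|^2$. Where $g>0$, the Cauchy--Schwarz inequality gives
$$
\cL(\eta^2g^2)\ge g^2\big(2\eta\cL\eta-6A\nabla\eta\cdot\nabla\eta\big)\ge-16nKg^2.
$$
So the $C^{1,1}$ function $\eta^2(g^+)^2+8nK\Phi$ is a subsolution of $\cL$ almost everywhere, and \eqref{step} follows from the maximum principle.

Assume $|u|\le1$, and let $|e|=1$ and $r=1/4$. By \eqref{subs}, we may apply \eqref{step} to $g=u_e$ and $\Phi=(1-u)^2$. This gives $|\nabla u|^2\le CnK$ in $B_{3/4}$. Applying it next to $g=u_{ee}$ and $\Phi=u_e^2$ gives $u_{ee}\le CnK$ in $B_{1/2}$. Finally, (H1) and $F(D^2u)=F(0)$ imply $\tr(D^2u)^-\le K\tr(D^2u)^+$.
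\end{proof}

Together, the two lemmas show that flatness in the mean controls the Hessian pointwise.

\begin{lemma}\label{flat}
There is a tame $H_1$ such that, for each smooth solution $u$ in $B_r(X_0)$ and each quadratic polynomial $P$,
$$
\sup_{B_{r/4}(X_0)}|D^2u-D^2P|\le\frac{H_1}{r^2}\fint_{B_r(X_0)}|u-P|.
$$
\end{lemma}

\begin{proof}
Scale to $B_1$, and put $w=u-P$ and $m=\fint_{B_1}|w|$. Choose $t\in\R$ with $F(D^2P+tI)=0$. Then $\tilde w=w-\frac t2|X|^2$ is a smooth solution. In particular, $\tilde A(X):D^2\tilde w=0$ for some $\tilde A(X)\in\cA_K$.

We first bound $t$, using only this linear equation. Changing signs if necessary, assume $t\ge0$. Then $\tilde A:D^2w\ge0$, and Lemma \ref{lmp} gives $w\le(180K)^nm$ in $\overline{B_{1/2}}$. The maximum principle for $\tilde w$ in $B_{1/2}$ now yields
$$
w\le(180K)^nm-\frac t8+\frac t{32}\quad\text{in }B_{1/4}.
$$
Since $\fint_{B_{1/4}}w\ge-4^nm$, we obtain $|t|\le22(180K)^nm$.

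Lemma \ref{lmp}, applied to $\pm\tilde w$, shows that $|\tilde w|\le(180K)^n(m+|t|)$ in $B_{1/2}$. Lemma \ref{bern} then bounds $|D^2\tilde w|$ in $B_{1/4}$ by a tame multiple of $m$. The same follows for $D^2w=D^2\tilde w+tI$.
\end{proof}

We can now find a scale at which the Hessian is nearly constant around most points. Write
$$
\omega(X,r)=\sup_{Y\in B_r(X)}|D^2u(Y)-D^2u(X)|.
$$
The square function estimate used below is the $L^2$ case of a theorem of Dorronsoro \cite{D}.

\begin{lemma}\label{scale}
There is a tame $H_2$ with the following property. Let $u$ be a smooth solution in $B_1$ with $|D^2u|\le1$, and let $J\ge1$ be an integer. Then there is $r\in[2^{-J-3},2^{-4}]$ such that
$$
\fint_{B_{1/4}}\omega(X,r)\,dX\le H_2J^{-1/2}.
$$
\end{lemma}

\begin{proof}
After subtracting an affine function, $|u|\le1$ and $|\nabla u|\le1$. Multiplying by a radial cutoff, we get $f\in C_c^\infty(B_1)$ with $f=u$ in $B_{1/2}$ and $|D^2f|^2\le Cn$.

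For $s>0$, let $P_{X,s}$ be the second order Taylor polynomial at $X$ of the function whose Fourier transform is $\hat f\,\mathbf 1_{\{|\xi|\le1/s\}}$. Set
$$
\beta(X,s)^2=s^{-4}\fint_{B_s}|(f-P_{X,s})(X+h)|^2\,dh.
$$
For fixed $h\in B_s$, the function $X\mapsto(f-P_{X,s})(X+h)$ is obtained from $f$ by a Fourier multiplier. The multiplier equals $e^{ih\cdot\xi}$ if $|\xi|>1/s$, and $e^{ih\cdot\xi}-1-ih\cdot\xi+\frac12(h\cdot\xi)^2$ otherwise. Its modulus is at most $\min\{1,(s|\xi|)^3\}$. With the unitary normalization of the Fourier transform, Plancherel's theorem gives
\begin{align*}
\sum_{j\in\mathbb Z}\int_{\R^n}\beta(X,2^{-j})^2\,dX
&\le\int_{\R^n}|\xi|^4|\hat f|^2\sum_{j\in\mathbb Z}\min\big\{(2^{-j}|\xi|)^{-4},(2^{-j}|\xi|)^2\big\}\,d\xi\\
&\le3\int_{\R^n}|D^2f|^2\le Cn|B_1|.
\end{align*}
Hence some $s=2^{-j}$ with $2\le j\le J+1$ satisfies $\fint_{B_{1/4}}\beta(X,s)^2\,dX\le Cn4^n/J$. For $X\in B_{1/4}$ we have $f=u$ in $B_s(X)$, so Lemma \ref{flat} gives $\omega(X,s/4)\le2H_1\beta(X,s)$. We take $r=s/4$ and apply the Cauchy--Schwarz inequality.
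\end{proof}

\section{$C^{2,\alpha}$ estimates with polynomial exponent}\label{sec proof}

The following lemma takes the place of the weak Harnack inequality. Recall that $\Theta=|D^2u+I|^2$.

\begin{lemma}\label{key}
There is a tame integer $H$ such that the following holds with $\rho=2^{-H}$. Let $u$ be a smooth solution in $B_1$ with $|D^2u|\le1$. Suppose that some $X_0\in\overline{B_\rho}$ satisfies
\begin{equation}\label{almost}
\Theta(X_0)\ge\sup_{B_1}\Theta-\frac1H.
\end{equation}
Then $|D^2u-D^2u(X_0)|\le1/4$ in $B_\rho$.
\end{lemma}

\begin{proof}
Let $\theta=1/H$ and $M_0=D^2u(X_0)$, and let $P$ be the second order Taylor polynomial of $u$ at $X_0$. Let $r$ be given by Lemma \ref{scale}. The integers $J$ and $H\ge3$ will be fixed at the end.

\smallskip
\emph{Step 1: a supersolution which controls the Hessian.} Define
$$
S=\theta-2(M_0+I):(D^2u-M_0).
$$
Since $M_0+I\ge0$, we have $\cL S\le0$. Also $S(X_0)=\theta$. Expanding the square in $\Theta$ and using \eqref{almost},
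$$
S=\theta-\big(\Theta-\Theta(X_0)\big)+|D^2u-M_0|^2\ge|D^2u-M_0|^2.
$$
Consequently,
\begin{equation}\label{S}
|D^2u-M_0|\le\sqrt S\le\frac{S+\theta}{2\sqrt\theta}\quad\text{in }B_1.
\end{equation}

\smallskip
\emph{Step 2: $u$ lies almost below $P$.} Let $E=\{h\in B_r:\ u(X_0+h)>P(X_0+h)\}$. For $X\in\overline{B_{1/4}}$ set
$$
W(X)=\frac1{r^2|B_r|}\int_E\Big(R_h(X)-\frac12\,h\cdot M_0h\Big)\,dh.
$$
This function is smooth, and $\cL W\ge0$ by \eqref{subs}. By the choice of $E$,
$$
W(X_0)=r^{-2}\fint_{B_r(X_0)}(u-P)^+.
$$
Taylor's formula gives $W(X)\le\omega(X,r)+|D^2u(X)-M_0|$. In view of \eqref{S}, the function
$$
V=W-\frac{S+\theta}{2\sqrt\theta}
$$
satisfies
$$
\cL V\ge0\quad\text{and}\quad V\le\omega(\cdot,r)\quad\text{in }B_{1/4},\qquad V(X_0)=W(X_0)-\sqrt\theta.
$$
We apply Lemma \ref{lmp} to $V$ in $B_{1/8}(X_0)\subset B_{1/4}$, and then Lemma \ref{scale}. The outcome is
\begin{equation}\label{below}
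r^{-2}\fint_{B_r(X_0)}(u-P)^+\le\eps:=H^{-1/2}+(180K)^nH_2J^{-1/2}.
\end{equation}

\smallskip
\emph{Step 3: $u$ is close to $P$.} Let $A_0=A(X_0)$. By \eqref{conc} at the point $X_0$,
$$
A_0:D^2(u-P)(Y)=A_0:\big(D^2u(Y)-M_0\big)\ge0\quad\text{for all }Y\in B_1.
$$
Put $s=r/\sqrt K$. The ellipsoid $\mathcal E=X_0+sA_0^{1/2}B_1$ satisfies $B_s(X_0)\subset\mathcal E\subset B_r(X_0)$. Since $(u-P)(X_0)=0$, the mean value inequality for the constant coefficient operator $A_0:D^2$ gives $\int_{\mathcal E}(u-P)\ge0$. Therefore $\int_{\mathcal E}|u-P|\le2\int_{\mathcal E}(u-P)^+$, and \eqref{below} implies
$$
s^{-2}\fint_{B_s(X_0)}|u-P|\le2K^{1+n/2}\eps.
$$
By Lemma \ref{flat},
$$
|D^2u-M_0|\le2H_1K^{1+n/2}\eps\quad\text{in }B_{s/4}(X_0).
$$

\smallskip
\emph{Step 4: choice of the constants.} Fix a tame integer $J$ such that
$$
2H_1K^{1+n/2}(180K)^nH_2J^{-1/2}\le\tfrac18.
$$
Then fix a tame integer $H$ such that
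$$
2H_1K^{1+n/2}H^{-1/2}\le\tfrac18\qquad\text{and}\qquad 2^{-H}\le2^{-J-6}K^{-1/2}.
$$
The second condition gives $2\rho\le s/4$, so $B_\rho\subset B_{s/4}(X_0)$. The lemma follows.
\end{proof}

\begin{lemma}\label{decay}
There is a tame $H_3$ such that every smooth solution in $B_1$ satisfies
$$
\omega(0,r)\le2\,r^{1/H_3}\,\omega(0,1),\qquad0<r\le1.
$$
\end{lemma}

\begin{proof}
Let $H_3=H(4nH+1)$. By scaling and iteration, it is enough to prove that $\omega(0,2^{-H_3})\le\frac12\omega(0,1)$. We subtract the Taylor polynomial at the origin and normalize, so that $D^2u(0)=0$ and $\omega(0,1)=1$.

The numbers $\Theta_k=\max_{\overline{B_{\rho^k}}}\Theta$ are nonincreasing in $k$ and lie in $[0,4n]$. Hence $\Theta_k-\Theta_{k+1}\le1/H$ for some $0\le k\le4nH$. Lemma \ref{key} applies to $\rho^{-2k}u(\rho^kX)$ and gives $\omega(0,\rho^{k+1})\le1/2$. Since $\rho^{k+1}\ge2^{-H_3}$, the proof is complete.
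\end{proof}

\begin{proof}[Proof of Theorem \ref{thm main}]
Choose $C_0$ so that $H_3\le(2K)^{C_0n}$. If $u$ is a smooth solution, Lemma \ref{bern} and scaling give $|\nabla u|+|D^2u|\le Cn^2K^2\sup|u|$ in $B_{3/4}$. Lemma \ref{decay}, applied in the balls $B_{1/4}(X)$ with $X\in B_{1/2}$, then gives the estimate.

In the general case, mollify $F$ and subtract a constant. This yields smooth operators $F_j$ satisfying (H1)--(H3), with $\eps_j=\sup|F_j-F|\to0$. For $R<1$, the problem
$$
F_j(D^2u_j)=0\ \text{ in }B_R,\qquad u_j=u\ \text{ on }\partial B_R,
$$
has a solution in $C^\infty(B_R)\cap C(\overline{B_R})$; see \cite[Chapter 9]{CC}. This is our only use of the classical Evans--Krylov theorem, and it is qualitative. Comparing $u$ with $u_j\pm\eps_j(R^2-|X|^2)$ shows that $u_j\to u$ uniformly in $B_R$. We apply the estimate to $u_j$ in slightly smaller balls, let $j\to\infty$, and then let $R\to1$.
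\end{proof}

\section{Applications}\label{sec appl}

The first application is a Schauder theorem with an explicit range of exponents.

\begin{corollary}[H\"older data]\label{cor schauder}
Let $0<\alpha<(2K)^{-C_0n}$ and $f\in C^{0,\alpha}(B_1)$. Assume that $F(X,\cdot)$ satisfies (H1)--(H3) for each $X\in B_1$, and that
$$
|F(X,M)-F(Y,M)|\le\tau|X-Y|^\alpha|M|.
$$
Then every bounded solution of $F(X,D^2u)=f(X)$ in $B_1$ satisfies
$$
\|u\|_{C^{2,\alpha}(B_{1/2})}\le C(n,K,\alpha,\tau)\big(\|u\|_{L^\infty(B_1)}+\|f\|_{C^{0,\alpha}(B_1)}\big).
$$
\end{corollary}

\begin{proof}
Consider the frozen equations $F(X_0,D^2w+N)=f(X_0)$, where $F(X_0,N)=f(X_0)$. Caffarelli's theorem (\cite{C}, \cite[Theorem 8.1]{CC}) gives the conclusion for each $\alpha<\bar\alpha$, provided their Dirichlet problems in a ball have solutions with a uniform interior $C^{2,\bar\alpha}$ estimate. The frozen operators satisfy (H1)--(H3), so Theorem \ref{thm main} supplies this estimate with $\bar\alpha=(2K)^{-C_0n}$.
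\end{proof}

\begin{remark}
The equations in Theorem \ref{thm opt} are invariant under multiplication of $u$ by small positive constants. So no flatness assumption can extend Corollary \ref{cor schauder} beyond $\alpha_*(n,K)$. In particular, differentiability of $F$ cannot be replaced by concavity in the $C^{2,\alpha}$ theorem of \cite{PT}, even for Pucci's operator and even for a fixed small $\alpha$.
\end{remark}

The second application concerns equations which are not uniformly elliptic. The ellipticity may degenerate like a power of $\log|X|$. With an exponent of size $e^{-cK}$, the same argument would only allow a degeneration of order $\log\log|X|$.

\begin{corollary}[Liouville theorem]
Let $F$ be concave and $C^1$ on an open convex set $\mathcal O\subset\Sym(n)$. Let $u\in C^2(\R^n)$ satisfy $D^2u\in\mathcal O$, $F(D^2u)=0$ and $DF(D^2u)>0$ in $\R^n$. Suppose that, for large $|X|$,
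$$
\frac{\lambda_{\max}\big(DF(D^2u(X))\big)}{\lambda_{\min}\big(DF(D^2u(X))\big)}\le(\log|X|)^{\frac1{3C_0n}},\qquad |u(X)|\le|X|^2e^{\sqrt{\log|X|}}.
$$
Then $u$ is a quadratic polynomial.
\end{corollary}

\begin{proof}
Let $A(Y)$ be $DF(D^2u(Y))$ divided by its least eigenvalue. For large $R$ and $Y\in B_R$ we have $A(Y)\in\cA_{K_R}$, where $K_R=(\log R)^{1/(3C_0n)}$. Define
$$
G_R(N)=\inf_{Y\in B_R}A(Y):\big(N+D^2u(0)-D^2u(Y)\big).
$$
Concavity of $F$ gives $G_R(D^2u(X)-D^2u(0))=0$ for $X\in B_R$. Thus $G_R$ satisfies (H1)--(H3) with ratio $K_R$. If $P$ is the Taylor polynomial of $u$ at the origin, Theorem \ref{thm main} applies to $R^{-2}(u-P)(RX)$, with exponent $\alpha_R=2^{-C_0n}(\log R)^{-1/3}$. For fixed $X$ we obtain
$$
|D^2u(X)-D^2u(0)|\le C'K_R^2\,e^{\sqrt{\log R}}\,(|X|/R)^{\alpha_R},
$$
with $C'$ independent of $R$. The right-hand side tends to zero as $R\to\infty$.
\end{proof}

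\section{Optimality in high dimensions}\label{sec opt}

We prove Theorem \ref{thm opt} for $n=2p$, writing $X=(x,y)\in\R^p\times\R^p$. For odd $n$ one adds a variable on which the solution does not depend. The passage from two operators to a two-phase problem in part (a) is the one used in \cite{CDS}.

\begin{proof}[Proof of Theorem \ref{thm opt}(a)]
Let $L_1=K\Delta_x+\Delta_y$ and $L_2=\Delta_x+K\Delta_y$. The substitution $x=\sqrt K x'$ turns $L_1$ into the Laplacian. On the unit sphere of the new variables write $|x'|=\cos\vartheta$ and $|y|=\sin\vartheta$. The surface measure has density proportional to $w(\vartheta)=\sin^{p-1}2\vartheta$. The cone $\{|y|<|x|\}$ becomes $\{\vartheta<\vartheta_0\}$, where $\tan\vartheta_0=\sqrt K$ and $\sin2\vartheta_0=\kappa$.

Let $\gamma(\gamma+2p-2)$, with $\gamma>0$, be the first Dirichlet eigenvalue of this spherical domain. As a test function take $1$ for $\vartheta\le\pi/4$, and $\int_\vartheta^{\vartheta_0}w^{-1}\big/\int_{\pi/4}^{\vartheta_0}w^{-1}$ for $\pi/4\le\vartheta\le\vartheta_0$. Substituting $s=\sin2\vartheta$, we find
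$$
\gamma(\gamma+2p-2)\le\Big(\int_0^{\pi/4}w\Big)^{-1}\Big(\int_{\pi/4}^{\vartheta_0}w^{-1}\Big)^{-1}\le4p\Big(\int_\kappa^1s^{1-p}\,ds\Big)^{-1}.
$$
Since $p\ge2$, this gives $\gamma\le\bar\gamma<1$.

The first eigenfunction defines a $\gamma$-homogeneous function $g_1$ which is positive and $L_1$-harmonic in $\{|y|<|x|\}$ and vanishes elsewhere. It is continuous, Lipschitz on the unit sphere, and invariant under $O(p)\times O(p)$. Hence $L_1g_1$ is a nonnegative measure, supported on $\{|x|=|y|\}$ and invariant under that group. Such a measure is also invariant under $(x,y)\mapsto(y,x)$, because this map preserves each orbit $\{|x|=|y|=t\}$. Therefore $g_2(x,y)=g_1(y,x)$ satisfies
$$
L_2g_2=L_1g_1\quad\text{in the sense of distributions in }\R^n.
$$

Since $2+\gamma$ is not an integer, the Fredholm alternative and Schauder estimates on the sphere give a $(2+\gamma)$-homogeneous function $u\in C^2(\R^n)$ with $L_1u=g_2$. Then $L_1(L_2u-g_1)=L_2g_2-L_1g_1=0$. An entire $L_1$-harmonic function which is homogeneous of degree $\gamma\in(0,1)$ vanishes, so $L_2u=g_1$. Thus $u\not\equiv0$ and
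$$
\min\{L_1u,L_2u\}=\min\{g_2,g_1\}=0.\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm opt}(b)]
Here $c,C,c_0,C_1$ depend only on $K$, and $p$ is large. Let $\eps=1/K$ and $m(t)=\min\{t,Kt\}$, so that $\cM(M)$ is the sum of $m$ over the eigenvalues of $M$.

\smallskip
\emph{Step 1: reduction to an ODE.} In $\{0<|y|\le|x|\}$ we look for
$$
u=\Big(\frac{|x|^2}2\Big)^{1+\delta}h(z),\qquad z=\frac{|y|^2}{|x|^2}\in(0,1],\qquad 0\le\delta\le\tfrac14.
$$
Put $b=h'$ and $a=(1+\delta)h-zh'$, so that $a'=\delta b-zb'$. Where $|x|^2=2$, the matrix $D^2u$ has the eigenvalues $a$ and $b$, each $p-1$ times, together with the block
$$
N=\begin{pmatrix}a&0\\0&b\end{pmatrix}+2zb'\begin{pmatrix}z&-\sqrt z\\-\sqrt z&1\end{pmatrix}+2\delta\begin{pmatrix}a-zb&\sqrt z\,b\\ \sqrt z\,b&0\end{pmatrix}.
$$
The equation is $(p-1)(m(a)+m(b))+\cM(N)=0$. By ellipticity it determines $zb'$ as a locally Lipschitz function of $(z,a,b,\delta)$, positively homogeneous in $(a,b)$, and
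\begin{equation}\label{bprime}
zb'=-k\big[p\,(m(a)+m(b))+e\big],\qquad \tfrac1{4K}\le k\le\tfrac12,\qquad|e|\le C\delta(|a|+|b|).
\end{equation}
We solve for $(a,b)$ with $z$ decreasing, starting from $a(1)=b(1)=1$. The function $h$ is recovered as $(a+zb)/(1+\delta)$.

Let $q=-a/b$, so that $q(1)=-1$. As long as $|q|\le1$, the function $b$ stays positive, and $q$ solves a scalar ODE of the form
\begin{equation}\label{q}
q'=-\delta+\frac kz\,(z-q)\big(p\,\ell(q)+e_1\big),\qquad|e_1|\le C_1\delta.
\end{equation}
Here $\ell(q)=-m(-q)-1$ vanishes at $q=\eps$ and has slope between $1$ and $K$. Put $\nu=2C_1\delta/p$. When $|q-\eps|\ge\nu$, the factor $p\ell(q)+e_1$ has the sign of $q-\eps$ and modulus at least $\frac p2|q-\eps|$. Consequently,
$$
q'<0\ \text{ if }q=-1,\qquad q'<0\ \text{ if }q=1,\ z<1,\qquad q'>0\ \text{ if }q=\tfrac\eps2,\ z\le\tfrac\eps4.
$$
In particular $q>-1$ for $z<1$. We stop the solution if $q$ reaches $1$.

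Let $\mathcal U$ be the set of $\delta$ for which $q$ reaches $1$. Let $\mathcal D$ be the set of $\delta$ for which $q(z)<\eps/2$ at some $z\le\eps/4$. By the three inequalities above, $\mathcal U$ and $\mathcal D$ are relatively open and disjoint.

\smallskip
\emph{Step 2: $0\in\mathcal D$.} For $\delta=0$ the constant $\eps$ solves \eqref{q}, so $q<\eps$. Suppose $q\ge\eps/2$ on $(0,\eps/4]$. Then $q'\ge c(\eps-q)/z$ there. This forces $\eps-q\to\infty$ as $z\to0$, a contradiction.

\smallskip
\emph{Step 3: $\delta_0=e^{-c_0p}\in\mathcal U$ for a suitable $c_0>0$.} Suppose instead that $q<1$ on $(0,1]$, and let $z_1=(1+\eps)/2$. If $q<\eps-\nu$ on all of $[z_1,1]$, then $q'\le-cp(\eps-q)$ there. Hence $\eps-q(z_1)\le2e^{-2c_0p}$ for some $c_0=c_0(K)>0$, which we now fix. For $\delta=\delta_0$ and large $p$ this is less than $\nu$, which is impossible. So $q\ge\eps-\nu$ somewhere in $[z_1,1]$. Since $q'<0$ whenever $q=\eps-\nu$ and $z\ge\eps$, we conclude that $q(\eps)\ge\eps-\nu$.

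Next consider the interval $I_p=[\eps-8C_1/p,\eps]$, whose length is $4\nu/\delta$. If $z\in I_p$ and $|q-\eps|\le\nu$, then $|z-q|\le C/p$ and $|p\ell(q)+e_1|\le C\delta$, so $q'\le-\delta/2$. It follows that $q(z_2)\ge\eps+\nu$ for some $z_2\in I_p$.

Finally, $q'<0$ whenever $z\le\eps$ and $q\ge\eps+\nu$. Thus $q\ge\eps+\nu$ on $(0,z_2]$, and then $q'\le-c\nu/z$ on $(0,\eps/2]$. This makes $q$ unbounded, a contradiction.

\smallskip
\emph{Step 4: conclusion.} By connectedness, some $\delta\in(0,\delta_0)$ lies in neither $\mathcal U$ nor $\mathcal D$. For this $\delta$ we have $\eps/2\le q<1$ on $(0,\eps/4]$. On that interval $b(q-z)=-(1+\delta)h$ is positive, and its logarithmic derivative $h'/h=-(1+\delta)/(q-z)$ is bounded. So $b$ and $a$ are bounded near $z=0$, and by \eqref{bprime} so is $zb'$.

Extend $u$ by $u(x,y)=u(y,x)$. It is $C^1$ across $\{|x|=|y|\}$ because $a(1)=b(1)$. Its Hessian is bounded by a multiple of $|X|^{2\delta}$, and the sets $\{x=0\}$ and $\{y=0\}$ have codimension $p\ge2$. Hence $u$ extends to a function in $C^{1,1}_{\rm loc}(\R^n)$ which solves $\cM(D^2u)=0$ almost everywhere, and therefore in the viscosity sense \cite{L}. It is nonzero and homogeneous of degree $2+\gamma$, with $\gamma=2\delta\le2e^{-c_0p}$.
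\end{proof}

\begin{remark}\label{rem KS}
We justify the comparison with linear equations made in the Introduction. Examples with arbitrarily small H\"older exponent go back to Safonov \cite{Sa}.

Let $K$ be a large integer. Let $g(s,t)$, with $s=|x|$ and $t=|y|$, be the positive homogeneous harmonic function in the cone $\{t<s\}\subset\R^{K+1}\times\R^2$ which vanishes on its boundary. The weight on the sphere is now $\cos^K\vartheta\,\sin\vartheta$. A test function equal to $1$ for $\vartheta\le\pi/6$ shows that $g$ has degree $\gamma\le C(\sqrt3/2)^K$. The equation
$$
g_{ss}+g_{tt}+\frac Ks\,g_s+\frac1t\,g_t=0
$$
can also be read in $\R^2\times\R^2$, where it takes the form $A(X):D^2g=0$ with $A(X)\in\cA_K$. Extend $g$ by $g(s,t)=-g(t,s)$. The extension is locally $C^{1,1}$ away from the origin and solves an equation of the same form almost everywhere. No smooth function touches it at the origin, from either side. It therefore satisfies both Pucci inequalities with ratio $K$ in $\R^4$, and its H\"older exponent is at most $Ce^{-cK}$.
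\end{remark}

\end{document}
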